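# The price of distance estimation and of nondeterminism in dense hypergraph testing

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose a property of $r$-uniform hypergraphs can be tested by sampling $q$ vertices. We show that the distance to it can be estimated by sampling $q^{r2^r+1}\,\mathrm{poly}(1/\varepsilon)$ vertices. The same exponent suffices to remove the certificate from a nondeterministic tester, for which the previous bound was a tower of height $4r-3$. We also show that, for both tasks, the exponent cannot be smaller than $(r+2)2^{r-2}$. The optimal exponent is therefore $\Theta(r2^r)$, and our bounds determine it within a factor of four for every $r\ge2$. For graphs, the lower bound answers a question of Gishboliner, Kushnir and Shapira in the negative.

## 1. Introduction

Fix $r\ge2$. Implicit constants may depend on $r$. For $r$-graphs $G,H$ on the same $n$ vertices, put $d(G,H)=|G\triangle H|/\binom nr$. A *property* $\mathcal P$ is a class of $r$-graphs closed under isomorphism. We write $\operatorname{dist}(G,\mathcal P)$ for the distance to the nearest member, and set it to $1$ if there is no member of order $n$.

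An *$\varepsilon$-tester* distinguishes $G\in\mathcal P$ from $\operatorname{dist}(G,\mathcal P)\ge\varepsilon$. An *$\varepsilon$-estimator* outputs $\operatorname{dist}(G,\mathcal P)$ within $\pm\varepsilon$. Both know $n$ and must succeed with probability $2/3$. An algorithm has *sample size* $q$ if, for every $n$, it inspects only the subgraph induced by $\min(q,n)$ uniformly random distinct vertices. By random relabelling, any algorithm with $Q$ adaptive edge queries can be run with sample size $rQ$ [GT].

A *$c$-coloured $r$-graph* gives one of $c$ colours to each ordered $r$-tuple of distinct vertices. Some, but not all, colours are declared present. The *shadow* consists of the $r$-sets that have an ordering with a present colour. The distance between two colourings is the fraction of $r$-sets on which they differ. Following [LV], a property is *nondeterministically testable* if it is the set of shadows of a testable coloured property.

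### Previous results

**Estimation.** Fischer and Newman [FN] proved that testable graph properties are estimable, with a tower-type loss. Lovász and Szegedy [LS] gave an analytic proof. Gishboliner, Kushnir and Shapira [GKS] reduced the loss to a double exponential. They asked whether testability with sample size $q(\varepsilon)$ implies estimability with complexity $q(\mathrm{poly}(\varepsilon))$ [GKS, Problem 1.8].

Recently, Carenini and Seth [CS] proved the bound $\mathrm{poly}(q(c\varepsilon),1/\varepsilon)$ for graphs. For $r\ge3$, Joos, Kim, Kühn and Osthus [JKKO] proved the qualitative equivalence using hypergraph regularity.

**Nondeterminism.** Lovász and Vesztergombi [LV] proved that nondeterministically testable graph properties are testable, without a bound. Gishboliner and Shapira [GS] gave a tower-type bound. Karpinski and Markó, working with parameters, obtained a triple exponential for graphs [KM1] and a tower of height $4r-3$ for $r$-graphs [KM2].

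I know of no earlier polynomial bound for either problem when $r\ge3$, and of no earlier lower bound on the exponent beyond the trivial one.

### Results

Put
$$a_r=(r+2)2^{r-2},\qquad u_r=r2^r+1<4a_r .$$

**Theorem 1.** Let $q\ge r$.

(a) If an $r$-graph property has an $\varepsilon/2$-tester with sample size $q$, then it has an $\varepsilon$-estimator with sample size
$$O\big((q\log(2/\varepsilon))^{u_r}\,\varepsilon^{-2^{r+1}}\big).$$

(b) If a property of $c$-coloured $r$-graphs has an $\varepsilon$-tester with sample size $q$, then its set of shadows has an $\varepsilon$-tester with sample size $O\big(q^{u_r}(\log c)^{2^r}\big)$.

For $r=2$, part (a) recovers the theorem of [CS], with a different proof and the explicit bound $q^9\varepsilon^{-8}\log^9(2/\varepsilon)$.

An algorithm *touches* a vertex if it queries an $r$-set containing it.

**Theorem 2.** Let $g$ be any function with $0<g(\varepsilon)\le\varepsilon$. There are a nonincreasing function $q$ and a sequence $\varepsilon_i\to0$ such that, with $q_i=q(g(\varepsilon_i))$, we have $1/\varepsilon_i=q_i^{o(1)}$ and the following hold.

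(a) Some $r$-graph property is $\varepsilon$-testable with sample size $q(\varepsilon)$ for every $\varepsilon$, but every $\varepsilon_i$-estimator for it must touch at least $q_i^{a_r-o(1)}$ vertices.

(b) Some property of $4$-coloured $r$-graphs is $\varepsilon$-testable with sample size $q(\varepsilon)$ for every $\varepsilon$, but every $\varepsilon_i$-tester for its set of shadows must touch at least $q_i^{a_r-o(1)}$ vertices.

These bounds hold for adaptive algorithms and, for each $i$, for infinitely many orders $n$.

Taking $r=2$ and $g(\varepsilon)=e^{-1/\varepsilon}$ answers Problem 1.8 of [GKS] negatively. For graphs the optimal exponent lies between $4$ and $9$. Its exact value remains open for every $r$.

### The method

The starting point is the lifting lemma of Lovász and Szegedy [LS, §2.5], which drives their proof of the Fischer–Newman theorem. To transfer an edit $W\le U$ of a graphon $U$ to a nearby graphon $U_n$, they form the ratio $W/U$ and multiply $U_n$ by it. In other words, *an edit is transferred through its conditional law*.

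We use this idea to transfer an optimal edit of a sample to the whole hypergraph. We condition on the data attached to a few pinned vertices, and use entropy in place of compactness. The entropy step is a form of correlation rounding [RT, BH], arranged in layers as in Aldous–Hoover theory [Au]. For graphs, [CS] also replaces edge variables by short vertex labels, using boosting.

Each layer of our argument squares the length of the labels. The lower bound shows that this squaring is unavoidable: one extra vertex per edge lets a tester verify polynomials of squared degree.

Besides standard concentration and entropy inequalities, we use only Linnik's theorem and the bivariate test quoted as Theorem 5.

## 2. The upper bound

A *tuple* is an ordered, possibly empty, list of distinct elements. Fix finite alphabets $\Sigma_0,\dots,\Sigma_j$. A *labelling of rank $j$* of a set assigns an element of $\Sigma_i$ to each tuple of length $i\le j$. The alphabets have *width* $L\in\mathbb N$ if
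$$\log_2|\Sigma_i|\le L^{j-i+1}\qquad(0\le i\le j).$$

Let $V$ be finite and $q\ge r$. A *payoff* is a function $\varphi(x,y)\in[0,1]$ of a sequence $x\in V^q$ and a labelling $y$ of $[q]$. We require it to vanish when $x$ has a repeated entry. A labelling $\Lambda$ of $V$ pulls back along an injective $x$ to a labelling $x^*\Lambda$ of $[q]$. Define
$$\operatorname{val}(\varphi)=\max_\Lambda\ \mathbb E_{x\in V^q}\,\varphi(x,x^*\Lambda).$$

An *exchangeable $k$-sample* is a random pair $(X,Y)$ in which $X$ is uniform on $V^k$, $Y$ is a labelling of $[k]$, and the joint law is invariant under permutations of $[k]$. Each label may depend on all of $X$.

Fix $\delta$ with $1/\delta\in\mathbb N$, and set
$$M_j(L)=q^{j+1}L\delta^{-2},\qquad K_0(L)=M_0(L),\qquad K_j(L)=M_j(L)+K_{j-1}\big(2^jLM_j(L)\big).$$
Induction on $j\le r$ gives
$$K_j(L)=O\big(q^{j2^j+1}L^{2^j}\delta^{-2^{j+1}}\big).\tag{1}$$

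**Lemma 3 (transfer).** Let $(X,Y)$ be an exchangeable $k$-sample of rank $j\le r$ and width $L$, where $k\ge K_j(L)$. Then every payoff satisfies
$$\mathbb E\,\varphi(X|_{[q]},Y|_{[q]})\le\operatorname{val}(\varphi)+(j+1)\delta .$$

*Proof.* We induct on $j$. Write $\operatorname{Ent}$ for Shannon entropy in bits.

For $j=0$ there is a single label $Y_\varnothing$. Take $L\delta^{-2}$ disjoint blocks of $q$ indices. The corresponding blocks of $X$ are independent, so their mutual informations with $Y_\varnothing$ sum to at most $\operatorname{Ent}(Y_\varnothing)\le L$. By symmetry each is at most $\delta^2$. By Pinsker's inequality, the law of $(X|_{[q]},Y_\varnothing)$ is within total variation $\delta$ of the product of its marginals. Under that product, the expected payoff is at most $\operatorname{val}(\varphi)$.

Now let $j\ge1$ and $M=M_j(L)$.

*Choosing the pinned set.* For a $j$-set $e$, let $Y_e$ be the list of labels of its $j!$ orderings. For $B$ disjoint from $e$, let $W(e,B)$ consist of $X|_{e\cup B}$ and the labels of all tuples in $e\cup B$ other than the orderings of $e$. By exchangeability,
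$$h(|B|)=\operatorname{Ent}(Y_e\mid W(e,B))$$
depends only on $|B|$. This function is nonincreasing and takes values in $[0,j!L]$. Hence some $b\in\{0,q,\dots,M-q\}$ satisfies
$$h(b)-h(b+q)\le j!\,\delta^2q^{-j}.$$
Let $B$ be the last $b$ indices of $[k]$. It is disjoint from $[q]$.

*Resampling the top labels.* Let $U$ consist of $X|_{[q]\cup B}$ and the labels of all tuples in $[q]\cup B$ with fewer than $j$ entries in $[q]$. It determines $W(e,B)$ for every $j$-set $e\subseteq[q]$.

Keep $U$, and redraw the $Y_e$ for $e\in\binom{[q]}j$ independently, each from its conditional law given $W(e,B)$. The relative entropy of the original joint law with respect to the new one is
$$\binom qj h(b)-\operatorname{Ent}\big((Y_e)_e\mid U\big).$$
Expand the last entropy by the chain rule. In each term, conditioning on $U$ and all the other $Y_{e'}$ can only lower the entropy, and it gives exactly $h(b+q-j)$. The relative entropy is therefore at most
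$$\binom qj\big(h(b)-h(b+q)\big)\le\delta^2 .$$
By Pinsker's inequality, resampling changes the expected payoff by at most $\delta$.

*Lowering the rank.* Define a labelling $Y'$ of $[k]\setminus B$ of rank $j-1$ as follows. For a tuple $s$ of length $i<j$, the label $Y'_s$ lists the $Y$-labels of all tuples of length at most $j$ obtained by inserting elements of $B$ into $s$. The list is indexed by the insertion pattern and includes $Y_s$. The base-two logarithm of its alphabet size is at most
$$\sum_{m=i}^j\binom mi M^{m-i}L^{j-m+1}\le 2^jLM^{j-i}\le(2^jLM)^{j-i}.$$
So $Y'$ has width $2^jLM$.

Condition on $X|_B=\xi$. The remaining coordinates of $X$, together with $Y'$, form an exchangeable sample of size at least $K_{j-1}(2^jLM)$. The data $U$ are now just $(X|_{[q]},Y'|_{[q]})$, and $W(e,B)$ is $(X|_e,Y'|_e)$.

By exchangeability, the conditional law of $Y_e$ given $(X|_e,Y'|_e)$ is a single kernel $\kappa_\xi$, the same for all $e$, which commutes with reorderings of $e$. On arguments of probability zero let $\kappa_\xi$ be uniform. This preserves the symmetry.

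Let $\varphi_\xi(x,y')$ be the expectation of $\varphi(x,y)$ when the labels of $y$ on tuples of length less than $j$ are read from $y'$, and its top labels are drawn independently from $\kappa_\xi$. By the resampling estimate and induction,
$$\mathbb E\,\varphi(X|_{[q]},Y|_{[q]})\le\delta+\mathbb E_\xi\operatorname{val}(\varphi_\xi)+j\delta .$$

*Lifting to $V$.* Given a labelling $\Lambda'$ of $V$ over the new alphabets, read off its lower labels and apply $\kappa_\xi$ independently to every $j$-subset of $V$. This is well defined by the symmetry of $\kappa_\xi$. The resulting random labelling $\Lambda$ satisfies
$$\mathbb E_\Lambda\,\varphi(x,x^*\Lambda)=\varphi_\xi(x,x^*\Lambda')$$
for every injective $x$. Hence $\operatorname{val}(\varphi_\xi)\le\operatorname{val}(\varphi)$, which completes the induction. ∎

**Corollary 4.** Let $\varphi$ have rank $r$ and width $L$. Let $k=K_r(L)$, let $X$ be uniform on $V^k$, and put
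$$\widehat v(X)=\max_Y\ \mathbb E_\pi\,\varphi(X\circ\pi,\pi^*Y),$$
where $Y$ ranges over labellings of $[k]$ and $\pi:[q]\to[k]$ is a uniform injection. Then $|\widehat v(X)-\operatorname{val}(\varphi)|\le(r+2)\delta$ with probability at least $2/3$.

*Proof.* Pull back an optimal labelling of $V$, using arbitrary labels where $X$ repeats a vertex. This shows $\mathbb E\widehat v\ge\operatorname{val}(\varphi)$.

Choosing $Y$ uniformly among the maximizers gives an exchangeable sample. So Lemma 3 gives $\mathbb E\widehat v\le\operatorname{val}(\varphi)+(r+1)\delta$.

Changing one coordinate of $X$ changes $\widehat v$ by at most $q/k$. Since $k\ge q^3\delta^{-2}$, McDiarmid's inequality gives $\Pr[|\widehat v-\mathbb E\widehat v|>\delta]\le2e^{-2q}<1/3$. ∎

**Proof of Theorem 1.** The payoffs below depend on $x$ only through its repetitions and the subgraph of $G$ that it induces. Thus $\widehat v$ can be computed with sample size $k$. If $n<q^2/\delta$, where $q$ is the arity of the payoff, we read all of $G$. Otherwise, conditioning on $x$ being injective changes any expected payoff by at most $\delta$.

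(a) We may assume that $\mathcal P$ has members of order $n$. Amplify the tester to error probability $\varepsilon/2$, using sample size $q'=O(q\log(2/\varepsilon))$. Let $\operatorname{rej}(H)$ be its rejection probability. As in [CS], consider the penalized distance
$$\Delta(G)=\min_H\big(d(G,H)+\operatorname{rej}(H)\big).$$

A nearest member of $\mathcal P$ shows that $\Delta(G)\le\operatorname{dist}(G,\mathcal P)+\varepsilon/2$. Conversely, every $H$ either is within $\varepsilon/2$ of $\mathcal P$ or has $\operatorname{rej}(H)\ge1-\varepsilon/2$. So $\Delta(G)\ge\operatorname{dist}(G,\mathcal P)-\varepsilon/2$.

Encode $H$ by one bit per ordered $r$-tuple, an $r$-set being an edge if some ordering has bit $1$. On an injective $x\in V^{q'}$, use the payoff
$$1-\tfrac12\mathbf 1\big[\{x_1,\dots,x_r\}\in G\triangle H\big]-\tfrac12\Pr[\text{the tester rejects }x^*H].$$
Its optimal mean over injective $x$ is $1-\Delta(G)/2$. Apply Corollary 4 and (1), with $L=1$ and $\delta$ a small multiple of $\varepsilon$.

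(b) Let the labels be the colours, so $L=\lceil\log_2c\rceil$. On each $r$-set where the shadow disagrees with $G$, replace all its colours by a fixed colour that gives the correct shadow. Let the payoff be the acceptance probability of the coloured tester on the corrected sample.

The corrected colourings are exactly those with shadow $G$. So the optimum is at least $2/3$ if $G$ is the shadow of a member. If $G$ is $\varepsilon$-far from all such shadows, then every corrected colouring is $\varepsilon$-far from the coloured property, and the optimum is at most $1/3$. Apply Corollary 4 with a small constant $\delta$. ∎

## 3. A proof system for polynomials of high degree

The lower bound follows the strategy of Fischer and Fortnow [FF]. Members of the property carry a proof, and erasing that proof changes few edges. Our proof must be checkable from a uniform sample of vertices.

We build it from the bivariate recursion of Ben-Sasson and Sudan [BS], together with folding [BBHR] and quotienting [BGKS]. The use of chance collisions is related to birthday repetition [AIM].

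Let $\ell$ be a large power of two. Asymptotic notation in Sections 3 and 4 refers to $\ell\to\infty$. Put
$$m=r+2,\qquad K=2^{r+2},\qquad D_t=\ell^{m2^t},\qquad D=D_{r-2}=\ell^{a_r}.$$
By Linnik's theorem there is a prime $p\equiv1\pmod{KD}$ with $p\le (KD)^{O(1)}$. Let $\mathbb F=\mathbb F_p$. For $d\mid D$, let $\mu(d)$ be the subgroup of $\mathbb F^*$ of order $Kd$. When $de\mid D$, the map $x\mapsto x^e$ sends $\mu(de)$ onto $\mu(d)$, with fibres of equal size.

We use the following form of the bivariate test of Polishchuk and Spielman [PS]; see [BS] for unequal degrees.

**Theorem 5.** There is an absolute constant $c_0$ with the following property. Let $A,A'\subseteq\mathbb F$, $s\le|A|/8$ and $t\le|A'|/8$. Let $R,C:A\times A'\to\mathbb F$ be such that every $R(\cdot,y)$ has degree at most $s$ and every $C(a,\cdot)$ has degree at most $t$. Then some polynomial $Q$ of bidegree at most $(s,t)$ satisfies $\Pr[C\ne Q]\le c_0\Pr[R\ne C]$.

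**Lemma 6 (gluing).** Let $de\mid D$. Let $x:V\to\mu(de)$ and $a:W\to\mu(e)$ be maps of finite sets, each with fibres of equal size. Let $R_v$ $(v\in V)$ be polynomials of degree at most $s\le Ke/8$, and let $C_w$ $(w\in W)$ have degree at most $t\le Kd/8$. Put
$$\eta=\Pr_{v,w}\big[R_v(a(w))\ne C_w(x(v)^e)\big].$$
Then some polynomial $P$ of degree at most $s+et$ satisfies $\Pr_v[R_v(x(v))\ne P(x(v))]=O(\eta)$.

*Proof.* Choose independent uniform representatives $v_y$ of the fibres of $x^e$ and $w_a$ of the fibres of $a$. Both
$$\Pr_{y,a}[R_{v_y}(a)\ne C_{w_a}(y)]\quad\text{and}\quad\Pr_{v,a}[R_v(a)\ne C_{w_a}(x(v)^e)]$$
have expectation $\eta$. Fix representatives for which their sum is at most $2\eta$.

Theorem 5 gives a polynomial $Q(a,y)$ that agrees with $C_{w_a}(y)$ outside an $O(\eta)$ fraction of pairs. Thus $\Pr_{v,a}[R_v(a)\ne Q(a,x(v)^e)]=O(\eta)$. Distinct polynomials of degree at most $s$ differ on at least half of $\mu(e)$. Hence $R_v=Q(\cdot,x(v)^e)$ for all but an $O(\eta)$ fraction of $v$. Take $P(X)=Q(X,X^e)$. ∎

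### The vertex set

Let $A=\mu(\ell)$, and define the groups
$$I_i=A^{i-1}\times\mu(\ell^{m-i})\quad(1\le i<m),\qquad I_m=A^{m-1},\qquad Z=I_2\times\dots\times I_m .$$

For $1\le i<m$, a triple $(\alpha,a,y)\in A^{i-1}\times A\times\mu(\ell^{m-i})$ *links* $(\alpha,y)\in I_i$ to $((\alpha,a),y^\ell)\in I_{i+1}$. Here and below, the last coordinate is omitted in $I_m$. The links form a simple biregular bipartite graph of density
$$|A|/|I_{i+1}|=\Theta(\ell^{2-m})=\Theta(\ell^{-r}).$$

Set $V=\mu(D)\times Z$ and $N=|V|$, so that $\ell^9D\le N\le\ell^{O(1)}$. Write $v=(x(v),z(v))$ and $x_t(v)=x(v)^{D/D_t}$. Then $x_t$ is uniform on $\mu(D_t)$, and $x_t=x_{t+1}^{D_t}$.

Call $f:\mu(D)\to\mathbb F$ *far* if it differs from every polynomial of degree less than $KD/16$ on at least half of $\mu(D)$. A uniformly random $f$ fails to be far with probability at most $p^{KD/16}\,2^{KD}p^{-KD/2}=o(1)$.

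**Lemma 7.** There is a system of $O(1)$ tables and $O(1)$ checks for an input $F:V\to\mathbb F$ with the following properties.

1. Each table is indexed by $V^j$ for some $1\le j\le r-1$, and its entries have $O(\ell\log\ell)$ bits. A check is applied to a sequence in $V^r$. It reads the input and the tables only at reordered subsequences of that sequence.
2. Each check can fail only on a fixed set of *active* sequences. This set has density $\pi=\Omega(\ell^{-r})$, and its density is still $\pi$ after any $r-1$ coordinates are fixed.
3. If $F=P\circ x$ with $\deg P<D$, then some tables pass all checks everywhere.
4. There is $\gamma=\gamma(r)>0$ such that, if $F=f\circ x$ with $f$ far, then for any tables some check fails on at least a $\gamma$ fraction of its active sequences.

*Proof.* For $0\le t\le r-2$ and a shift $h\in Z$, we define a system $\Pi_t(h)$. Its tables have arity at most $t+1$, and its checks have arity $t+2$. Let $\operatorname{err}$ be the sum, over the checks, of the probability of failing conditioned on being active. We prove two statements by induction.

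- *Completeness.* If $F=P\circ x_t$ and $\deg P<D_t$, some tables have $\operatorname{err}=0$.
- *Soundness.* For any $F$ and any tables, some $P$ of degree less than $2^tD_t$ satisfies $\Pr[F\ne P\circ x_t]=O(\operatorname{err})$.

**The system $\Pi_0(h)$.** Give each vertex the locations
$$\lambda_1(v)=x_0(v)^\ell\in I_1,\qquad\lambda_i(v)=h_iz_i(v)\in I_i\quad(2\le i\le m).$$
The tables assign to $v$ polynomials $R^1_v,\dots,R^m_v$ of degree less than $\ell$. There are $m$ checks on a pair $(v,w)$.

- Check $0$ is always active and requires $F(v)=R^1_v(x_0(v))$.
- Check $i$, for $1\le i<m$, is active if some $(\alpha,a,y)$ links $\lambda_i(v)$ to $\lambda_{i+1}(w)$. It then requires $R^i_v(a)=R^{i+1}_w(y)$.

For completeness, start with $P_\varnothing=P$. Recursively write $P_\alpha(X)=Q_\alpha(X,X^\ell)$, where $Q_\alpha$ has degree less than $\ell$ in its first variable, and put $P_{\alpha,a}=Q_\alpha(a,\cdot)$. Set $R^i_v=Q_\alpha(\cdot,y)$ when $\lambda_i(v)=(\alpha,y)$. This makes sense for $i=m$, because $Q_\alpha$ is then independent of $y$. Check $0$ holds, and both sides of check $i$ equal $P_{\alpha,a}(y)$.

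For soundness, choose independently, for each $i\ge2$ and each $\lambda\in I_i$, a uniform vertex with that location. Give its polynomial, now called $R^i_\lambda$, to every vertex with that location. This preserves $\operatorname{err}$ in expectation, so fix a choice that does not increase it.

For $1\le i<m$ and $\alpha\in A^i$, define $F_\alpha(y)=R^{i+1}_{\alpha,y^\ell}(y)$ on $\mu(\ell^{m-i})$. We claim that $F_\alpha$ differs from a polynomial $C_\alpha$ of degree less than $\ell^{m-i}$ on a fraction of points whose average over $\alpha$ is $O(\operatorname{err})$.

For $i=m-1$, the function $F_\alpha$ is itself such a polynomial. Suppose the claim holds for some $i\ge2$. By check $i$,
$$\Pr_{\alpha\in A^{i-1},\,a,\,y}\big[R^i_{\alpha,y}(a)\ne C_{\alpha,a}(y)\big]=O(\operatorname{err}).$$
For each $\alpha$, apply Lemma 6 with $e=\ell$ and $d=\ell^{m-i}$ to the polynomials $R^i_{\alpha,x^\ell}$, $x\in\mu(de)$. This proves the claim for $i-1$.

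Finally, apply the same argument to check $1$ and the polynomials $R^1_v$, $v\in V$. It gives $P$ of degree less than $\ell^m$ with $R^1_v(x_0(v))=P(x_0(v))$ for all but an $O(\operatorname{err})$ fraction of $v$. Check $0$ finishes the base case.

**The system $\Pi_{t+1}(h)$.** There is a table $J:V^2\to\mathbb F$, together with the following copies of $\Pi_t$, each with its own tables.

- For each $v$, a copy of $\Pi_t(hz(v))$ with input $w\mapsto J(v,w)$.
- For each $w$, a copy of $\Pi_t(hz(w))$ with input
$$v\mapsto F(v)+\big(x_t(w)-x_{t+1}(v)\big)J(v,w).$$

In each of these two families, the vertex indexing the copy becomes an additional coordinate of every table and check. Activation probabilities do not depend on the shift. So $\operatorname{err}$ is the sum of the average errors of the two families.

For completeness, write $P(X)=Q(X,X^{D_t})$, with $Q$ of degree less than $D_t$ in each variable. Since $Q(x_{t+1}(v),x_t(v))=F(v)$, the quotient
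$$\frac{Q(T,x_t(v))-F(v)}{T-x_{t+1}(v)}$$
is a polynomial in $T$ of degree less than $D_t$. Let $J(v,w)$ be its value at $T=x_t(w)$. The inputs in the second family are then $v\mapsto Q(x_t(w),x_t(v))$. Induction applies to every copy.

For soundness, induction gives polynomials $J_v$ and $C_w$ of degree less than $2^tD_t$ that approximate the inputs of the two families. Put
$$R_v(T)=F(v)+(T-x_{t+1}(v))J_v(T).$$
Then $\Pr[R_v(x_t(w))\ne C_w(x_t(v))]=O(\operatorname{err})$ and $R_v(x_{t+1}(v))=F(v)$. Lemma 6 with $d=e=D_t$ gives the required polynomial. Its degree is at most $2^tD_t+D_t(2^tD_t-1)<2^{t+1}D_{t+1}$.

**Conclusion.** Use $\Pi_{r-2}(1)$. Properties 1 and 3 are immediate. Property 4 follows from soundness, since $2^{r-2}D=KD/16$.

For property 2, a check on $(c_1,\dots,c_{r-2},v,w)$ is a base check on $(v,w)$ with shift $\prod_jz(c_j)$. Check $0$ is always active. For check $i\ge1$, let just one coordinate vary. Then either one of $\lambda_i(v),\lambda_{i+1}(w)$ is uniform and the other is fixed, or both are uniform and independent. By biregularity, in each case they are linked with probability equal to the density of the link graph. ∎

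## 4. Encoding the proof in an unlabelled hypergraph

Concatenate all table entries at a tuple into a *word* of $B=O(\ell\log\ell)$ bits, padding as needed. Decode invalid words by a fixed default. Put $k=\lceil\ell\log^3\ell\rceil$. Choose $\beta>0$ small in terms of $r$ and $\gamma$, then $\zeta>0$ small in terms of $\beta$, and put $\eta=\zeta/400$.

The set of *types* is $\mathcal T=V\times\mathbb F$. A function $f:\mu(D)\to\mathbb F$ gives each vertex the type $\tau_f(v)=(v,f(x(v)))$.

Choose a random *template* $T$, independently on the $r$-subsets of $\mathcal T$. Each set gets the value $0$ or $1$, with probability $(1-\eta)/2$ each. Otherwise it gets a uniformly random *address* $(s,b)$, where $s$ is a tuple of between $1$ and $r-1$ of its elements and $b\in[B]$. The values $0$ and $1$ will identify the vertices, in the spirit of robustly self-ordered graphs [GW]. The addresses will hold the proof.

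**Lemma 8.** For some constant $c>0$ and all large $\ell$, there is a template with the following properties, for every $f$.

- **(T1)** If injections $\sigma,\tau:[k]\to\mathcal T$ differ in at least $\beta k$ places, then $\{T(\sigma e),T(\tau e)\}=\{0,1\}$ for at least a $\beta/10$ fraction of the $r$-sets $e\subseteq[k]$.
- **(T2)** For each $v\in V$ and each type $t\ne\tau_f(v)$, at least $1/6$ of the $(r-1)$-sets $e\subseteq V\setminus\{v\}$ satisfy $t\notin\tau_fe$, $\;T(\tau_f(e\cup\{v\}))=1$ and $T(\tau_fe\cup\{t\})=0$.
- **(T3)** $T(\tau_fe)$ is an address for at most a $2\eta$ fraction of the $r$-sets $e\subseteq V$.
- **(T4)** Let $U\subseteq V$ with $|U|\ge N/2$, and let $1\le j<r$. All but at most $\beta N^j$ tuples $s$ of length $j$ in $U$ are *readable*: for every $b\in[B]$, at least $cN^{r-j}/B$ of the $r$-sets $e\subseteq U$ have $T(\tau_fe)=(\tau_fs,b)$.

*Proof.* We show that each property holds with probability $1-o(1)$. There are only $p^{KD}=e^{o(N)}$ functions $f$.

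For (T1), at least a $\beta-o(1)$ fraction of the sets $e$ have $\sigma e\ne\tau e$. The corresponding arcs $(\sigma e,\tau e)$ form a loopless digraph with in-degrees and out-degrees at most one. So it has a matching containing at least a third of the arcs. Each arc of the matching receives the values $\{0,1\}$ independently, with probability $(1-\eta)^2/2>0.4$. By Chernoff's bound, the failure probability is $e^{-\Omega(k^r)}$. There are only $e^{O(k\log\ell)}$ pairs of injections.

For (T2), ignore the $o(1)$ fraction of sets with $t\in\tau_fe$. The remaining events are independent and have probability $(1-\eta)^2/4>1/5$. Chernoff's bound gives failure probability $e^{-\Omega(N)}$, which suffices for a union bound over $f,v,t$. The same argument proves (T3).

For (T4), fix $f$, $U$ and $j$, a family of $\lceil\beta N^j\rceil$ tuples, and an index $b$ for each tuple. The number of $r$-sets in $U$ carrying one of these addresses is a sum of independent indicators. For small $c$, its mean is at least $2\lceil\beta N^j\rceil cN^{r-j}/B$. So the probability that all these addresses are too rare is $e^{-\Omega(N^r/B)}$. There are $e^{O(N^{r-1}\log\ell)}$ choices in all, and $B\log\ell=o(N)$. ∎

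Fix such a template. Define the $r$-graph
$$G_f=\Big\{e\in\tbinom Vr:T(\tau_fe)=1\Big\}.$$

For each polynomial $P$ of degree less than $D$, fix tables as in Lemma 7(3), and call their words *honest*. Form $\Gamma_P$ from $G_P$ by adding every $e$ such that $T(\tau_Pe)=(\tau_Ps,b)$ and bit $b$ of the honest word at $s$ is $1$. By (T3),
$$d(G_P,\Gamma_P)\le2\eta.\tag{2}$$

Let $\mathcal H$ be the class of $r$-graphs which, after their isolated vertices are deleted, are isomorphic to an induced subgraph of some $\Gamma_P$. This class is closed under taking induced subgraphs and under deleting all edges at a vertex.

**Lemma 9.** Let $\ell$ be large, let $f$ be far, and let $d(H,G_f)\le\zeta$. Then a uniform $k$-subset $S\subseteq V$ satisfies $H[S]\notin\mathcal H$ with probability at least $0.9$.

*Proof.* Write $\tau=\tau_f$, and call the sets in $H\triangle G_f$ *edited*. Let $U$ be the set of vertices $v$ such that at most $1/20$ of the $r$-sets containing $v$ are edited. Then $|V\setminus U|\le20\zeta N$.

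*Decoding tables from $H$.* For a readable tuple $s$, define bit $b$ of its word as the majority value of $H$ on the sets $e\subseteq U$ with $T(\tau e)=(\tau s,b)$. Break ties, and fill all other table entries, arbitrarily.

By Lemma 7(4), some check, of active density $\pi$, fails on a set of density at least $\gamma\pi$ in $V^r$. Discard the sequences that contain a vertex outside $U$ or an unreadable tuple of length less than $r$. By Lemma 7(2) and (T4), this removes density $O(\beta)\pi$. Also discard sequences with a repeated vertex, which have density $O(1/N)=o(\pi)$. The remaining set $\mathcal B$ has density $\nu\ge\gamma\pi/2$.

*Four likely events.* Since $k^2=o(N)$, we may generate $S$ by $k$ independent draws, at a cost of $o(1)$ in probability. We claim that the following all hold with probability at least $0.95-o(1)$.

(i) $S$ contains a sequence of $\mathcal B$.

(ii) Less than a $\beta/20$ fraction of the $r$-sets in $S$ are edited, and $|S\setminus U|<\beta k/(20r)$.

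(iii) For each $v\in S\cap U$ and each type $t\ne\tau(v)$, at least $1/10$ of the $(r-1)$-sets $e\subseteq S\setminus\{v\}$ satisfy $e\cup\{v\}\in H$, $\;t\notin\tau e$ and $T(\tau e\cup\{t\})=0$.

(iv) For each readable tuple $s$ in $S$ and each $b$, some $e\subseteq S\cap U$ has $T(\tau e)=(\tau s,b)$ and takes the majority value in $H$.

For (i), take $r$ disjoint groups of $k'=\lfloor k/r\rfloor$ draws, and count the sequences of $\mathcal B$ whose $i$th entry comes from the $i$th group. The mean is $k'^r\nu$. Two such sequences that share some, but not all, draws both lie in $\mathcal B$ with probability at most $\nu\pi$, by Lemma 7(2). So the variance divided by the squared mean is
$$O\!\left(\frac{\pi}{k\nu}+\frac1{k^r\nu}\right)=o(1),$$
and Chebyshev's inequality applies.

Event (ii) fails with probability $O(\zeta/\beta)<0.05$, by Markov's inequality.

In (iii), the expected fraction is at least $1/6-1/20-o(1)>0.11$, by (T2). McDiarmid's inequality gives failure probability $e^{-\Omega(k)}$ for each of the $k|\mathcal T|$ choices of a draw and a type.

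For (iv), condition on the draws forming $s$, and split the other draws into $\Omega(k)$ groups of size $r-|s|$. Each group completes $s$ suitably with probability at least $c/(2B)$. The failure probability is $e^{-\Omega(k/B)}=e^{-\Omega(\log^2\ell)}$, and there are $\ell^{O(1)}$ choices of $(s,b)$.

*These events exclude $H[S]\in\mathcal H$.* Suppose that $\iota$ embeds the non-isolated part of $H[S]$ as an induced subgraph of $\Gamma_P$. Extend $\tau_P\circ\iota$ to an injection $\sigma:S\to\mathcal T$. By (iii), no vertex of $S\cap U$ is isolated.

If $\{T(\sigma e),T(\tau e)\}=\{0,1\}$, then $e$ is edited or contains an isolated vertex. By (ii), this happens for less than a $\beta/10$ fraction of the sets $e$. By (T1), $\sigma$ and $\tau$ differ on fewer than $\beta k$ vertices.

Suppose that $\sigma(v)\ne\tau(v)$ for some $v\in S\cap U$, and apply (iii) with $t=\sigma(v)$. As $\beta$ is small, one of the sets $e$ it provides lies in $U$ and has $\sigma=\tau$ on all its vertices. Then $e\cup\{v\}$ is an edge of $H$, but $T(\sigma(e\cup\{v\}))=0$. This is impossible for an embedding.

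Therefore $\sigma=\tau$ on $S\cap U$. In other words, on $S\cap U$ the map $\iota$ is the identity and $f\circ x=P\circ x$. By (iv), the decoded word of every readable tuple in $S$ is its honest word. So the honest tables for $P$ fail the check on the sequence given by (i). This contradicts Lemma 7(3). ∎

## 5. Proof of Theorem 2

### A testable property at one scale

Fix an integer $w\ge2$, put $\theta=w^{-r}$, and let $\ell$ be large. We consider orders $n$ divisible by $wN$. Let $e(G)$ be the edge density of $G$, and let $\rho(G)$ be the probability that $2wk$ random distinct vertices induce an $r$-graph outside $\mathcal H$. Define
$$\Phi(G)=\frac{e(G)}\theta+3\rho(G),\qquad\mathcal P_{w,\ell}=\{G:\Phi(G)\le2\}.$$
This property is closed under isomorphism and contains the empty $r$-graph.

**Lemma 10.** $\mathcal P_{w,\ell}$ is $\varepsilon$-testable with sample size $O((wk+\theta^{-2})\varepsilon^{-2})$. If $\varepsilon\ge4\theta$, then sample size $O(\varepsilon^{-2})$ suffices.

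*Proof.* If $n\le2r/\varepsilon$, read the whole input. Otherwise, suppose that $\Phi(G)\le2+\varepsilon/2$. Isolate vertices one at a time, until the density has dropped by $\varepsilon\theta/2$ or no edges remain. This never increases $\rho$. So the result lies in $\mathcal P_{w,\ell}$, at distance at most $\varepsilon\theta/2+r/n<\varepsilon$ from $G$.

It therefore suffices to estimate $\Phi$ within $\varepsilon/4$. This takes $O(\varepsilon^{-2})$ samples of $2wk$ vertices and $O((\varepsilon\theta)^{-2})$ random $r$-sets.

If $\varepsilon\ge4\theta$, then members have density at most $\varepsilon/2$, while $\varepsilon$-far inputs have density at least $\varepsilon$. Estimating the density suffices. ∎

For an $r$-graph $G$ on $V$, form $\widetilde G$ as follows. Replace each vertex by a class of $n/(wN)$ vertices, replace each edge by the complete $r$-partite $r$-graph on its classes, and add $n-n/w$ isolated vertices. Put $\varepsilon_*=\zeta\theta/200$.

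**Lemma 11.** If $\deg P<D$, then $\operatorname{dist}(\widetilde G_P,\mathcal P_{w,\ell})\le\varepsilon_*$. If $f$ is far, then $\operatorname{dist}(\widetilde G_f,\mathcal P_{w,\ell})>5\varepsilon_*$.

*Proof.* With probability $1-o(1)$, a sample of $2wk$ vertices contains at least $k$ vertices from the classes, and no two from the same class.

In particular, $\rho(\widetilde\Gamma_P)=o(1)$. Also $e(\widetilde\Gamma_P)\le\theta$, so $\widetilde\Gamma_P\in\mathcal P_{w,\ell}$. By (2), its distance from $\widetilde G_P$ is at most $2\eta\theta=\varepsilon_*$.

Now let $d(H,\widetilde G_f)\le5\varepsilon_*=\zeta\theta/40$. Choose one random vertex from each class, and let $H'$ be the $r$-graph on $V$ that $H$ induces on these vertices. At least a $\theta/2$ fraction of all $r$-sets meet $r$ distinct classes. Hence $\mathbb E\,d(H',G_f)\le\zeta/20$, and $d(H',G_f)\le\zeta$ with probability at least $0.95$.

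Given the event in the first paragraph, the first $k$ sampled vertices that lie in the classes are distributed as a uniform $k$-subset of such a random choice. Since $\mathcal H$ is closed under induced subgraphs, Lemma 9 gives
$$\rho(H)\ge0.95\cdot0.9-o(1)>2/3 .$$
Thus $H\notin\mathcal P_{w,\ell}$. ∎

### Indistinguishability

Compare $\widetilde G_P$, for a uniform polynomial $P$ of degree less than $D$, with $\widetilde G_f$, for a uniform function $f$. The answer to a query depends on the function only through its values at the $x$-coordinates of the queried vertices. The values of $P$ at any $D$ distinct points are independent and uniform.

So an adaptive algorithm that touches at most $D$ vertices sees the same distribution of transcripts in both cases. Since $f$ is far with probability $1-o(1)$, Lemma 11 yields:

> $(*)$ No algorithm touching at most $D=\ell^{a_r}$ vertices distinguishes $\operatorname{dist}(G,\mathcal P_{w,\ell})\le\varepsilon_*$ from $\operatorname{dist}(G,\mathcal P_{w,\ell})>5\varepsilon_*$ with success probability $2/3$.

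### Combining the scales

Choose $w_1<w_2<\cdots$ so that $\theta_i=w_i^{-r}$ and $\varepsilon_i=\zeta\theta_i/200$ satisfy $16\theta_{i+1}\le g(\varepsilon_i)$. Then choose $\ell_1<\ell_2<\cdots$ large enough for the preceding lemmas, and so large that $w_i/g(\varepsilon_i)=\ell_i^{o(1)}$. Let $k_i$ and $N_i$ be the corresponding values of $k$ and $N$.

Choose pairwise disjoint infinite sets $\mathcal N_i$ of multiples of $w_iN_i$. Let $\mathcal P$ agree with $\mathcal P_{w_i,\ell_i}$ on the orders in $\mathcal N_i$, and let it contain all $r$-graphs of the other orders. By Lemma 10, for a suitable constant $C$, it is $\varepsilon$-testable with sample size
$$q_0(\varepsilon)=\Big\lceil C\varepsilon^{-2}\Big(1+\max_{i:\ \varepsilon<4\theta_i}(w_ik_i+\theta_i^{-2})\Big)\Big\rceil,$$
where an empty maximum is zero. Put $q(\varepsilon)=C'q_0(\varepsilon/4)$ for a large integer constant $C'$.

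Exactly the scales $1,\dots,i$ enter the maximum defining $q_i=q(g(\varepsilon_i))$. Hence $q_i=\ell_i^{1+o(1)}$ and $1/\varepsilon_i=q_i^{o(1)}$. By $(*)$, an $\varepsilon_i$-estimator must touch more than $\ell_i^{a_r}=q_i^{a_r-o(1)}$ vertices. This proves (a).

For (b), read the four colours as pairs of bits. A colouring then describes two $r$-graphs $(G,H)$, one for each bit, of which $G$ is the shadow. On orders in $\mathcal N_i$, require that $H\in\mathcal P$ and $d(G,H)\le\varepsilon_i$. On other orders, require nothing.

Suppose that $H$ is within $\varepsilon/4$ of some $H'\in\mathcal P$ and that $d(G,H)\le\varepsilon_i+\varepsilon/4$. Replace $H$ by $H'$, and move $G$ towards $H'$. This reaches the coloured property after changing at most $\frac34\varepsilon\binom nr+1$ sets. So it suffices to $\varepsilon/4$-test $H$ and to estimate $d(G,H)$ within $\varepsilon/8$, reading the whole input if $\binom nr\le4/\varepsilon$. This takes sample size at most $q(\varepsilon)$.

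On orders in $\mathcal N_i$, the set of shadows is $\{G:\operatorname{dist}(G,\mathcal P)\le\varepsilon_i\}$. An $\varepsilon_i$-tester for it solves the problem in $(*)$. This proves (b). ∎
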